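\documentclass[oneside,british]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Minkowski measurability of geometrically infinite limit sets]{Minkowski measurability of geometrically infinite limit sets and application to circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic area of the $\e$-neighbourhoods of the limit set $\Lambda$ of a finitely generated, geometrically infinite Kleinian group of bounded geometry. The area has order $(\log 1/\e)^{-1/2}$, and the local Minkowski content exists if and only if each degenerate end has an asymptotic volume density. If the densities are approached at a power rate, as they are for pseudo-Anosov ends, the Minkowski content equals $\sqrt\pi/2$ times the Hausdorff measure $\mathcal H^\varphi(\Lambda)$ in the iterated logarithm gauge of Bishop and Jones. As an application we obtain counting and equidistribution theorems for geometrically infinite circle packings, which are not covered by the theorem of Oh and Shah. Under the same rate condition the number of circles of radius larger than $\e$ is asymptotic to
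$\frac{1}{8\sqrt\pi}\mathcal H^\varphi(\Lambda)\,\e^{-2}(\log 1/\e)^{-3/2}$.
Thus, for these packings, the analogue of the Apollonian constant is universal and has a closed form.
\end{abstract}
\subjclass[2020]{28A75, 28A78, 30F40, 52C26}
\keywords{Minkowski content; Kleinian group; degenerate end; circle packing; Apollonian constant; Hausdorff measure}
\maketitle

\section{Introduction}

Limit sets of finitely generated Kleinian groups come in two kinds. The geometrically finite ones include the Apollonian gaskets and the quasi-Fuchsian circles. The geometrically infinite ones arise, for instance, on the boundaries of deformation spaces. Unless they fill the sphere, they have area zero and Hausdorff dimension two \cite{BJ1}, so dimension does not distinguish between them.

For an Apollonian gasket $F$ of dimension $D$, Kesseb\"ohmer and Kombrink \cite{KK} relate three finer quantities: the Minkowski content, the Hausdorff measure $\mathcal H^D(F)$, and the leading coefficient of the circle counting function of Kontorovich and Oh \cite{KO}. These are constant multiples of one another. The factor between the last two is the Apollonian constant, whose value Oh asked for in \cite{Oh}. It involves an exact Hausdorff measure, and \cite{KK} gives a lower bound for it.

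Our aim is to obtain the corresponding theory for geometrically infinite groups. The counting theorem of Oh and Shah \cite{OS} requires a finite Bowen--Margulis--Sullivan measure, and the renewal theory in \cite{KK} requires a Gibbs state of finite mean. Neither is available here, since the Poincar\'e series converges at its critical exponent.

We work with groups of bounded geometry. To each degenerate end we attach a harmonic function, and we measure the volume of the end per unit increase of this function. We show that the local Minkowski content, with a logarithmic normalisation, exists precisely when this volume density has a limit in every end (Thm.~\ref{thm:criterion}). The same condition decides whether the circles of a packing obey an asymptotic law (Thm.~\ref{thm:circles}). Both the Minkowski content and the Hausdorff measure depend on the densities, but the dependence cancels in their ratio. Let
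\begin{equation}\label{eq:gauge}
 \varphi(r)=r^2\sqrt{\log\tfrac1r\cdot\log\log\log\tfrac1r},
\end{equation}
and suppose that the densities are approached at a power rate. Then, as $\e\to0$,
\begin{align*}
 \operatorname{area}(\Lambda_\e)&\sim\frac{\sqrt\pi}{2}\,\mathcal H^\varphi(\Lambda)\,\Big(\log\frac1\e\Big)^{-1/2},\\
 \#\{\text{circles of radius}>\e\}&\sim\frac1{8\sqrt\pi}\,\mathcal H^\varphi(\Lambda)\,\e^{-2}\Big(\log\frac1\e\Big)^{-3/2}.
\end{align*}
Both formulae also hold locally (Thm.~\ref{thm:hausdorff} and Cor.~\ref{cor:constant}). They apply to all the groups in our class whose degenerate ends are asymptotically periodic (Sec.~\ref{sec:periodic}). We do not treat parabolic elements or unbounded geometry, and we do not compute the Apollonian constant itself.

Several earlier ideas are essential. Sullivan \cite{Su} found the positive harmonic function of linear growth on a degenerate end and the associated conformal measure. Bishop and Jones \cite{BJ2}, using martingale ideas that go back to Makarov \cite{Ma}, proved that $0<\mathcal H^\varphi(\Lambda)<\infty$ for the groups considered here. Our contribution to that question is the exact value. Spectral counting goes back to Lax and Phillips \cite{LP}. Boulanger \cite{Bo} compared orbital counting functions with heat kernels, and obtained the order of growth $\ee^{2R}R^{-3/2}$ of the orbits of our groups up to multiplicative constants. We use the same comparison. Exact orbit asymptotics for abelian covers of compact manifolds are due to Pollicott and Sharp \cite{PS}. Our main new tools are an asymptotic formula for the resolvent, in which each degenerate end is replaced by a vibrating string (Lem.~\ref{lem:resolvent}), and a law of the iterated logarithm with exact constant (Lem.~\ref{lem:rays}).

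Sec.~\ref{sec:defs} contains the definitions and Sec.~\ref{sec:main} the main results. Sec.~\ref{sec:appl} treats circle packings, orbit counting and periodic ends. After the preliminaries of Sec.~\ref{sec:prelim}, the proofs are given in Sec.~\ref{sec:proofs}.

\section{Basic definitions}\label{sec:defs}

\subsection{Geometrically infinite groups of bounded geometry}

We write $\HH=\{(z,y):z\in\mathbb C,\ y>0\}$, and $\lambda_2$ for Lebesgue measure on $\mathbb C$. Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be discrete and torsion-free, with limit set $\Lambda$ and quotient $M=\Gamma\backslash\HH$. Functions on $M$ are identified with their lifts. Throughout we assume:
\begin{enumerate}[label=(\Alph*)]
\item $\Gamma$ is finitely generated and geometrically infinite.
\item $\Lambda$ is not the whole sphere, and is normalised so that $\infty\notin\Lambda$.
\item The injectivity radius of $M$ is bounded away from zero.
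\end{enumerate}
Let $\mathcal C\subset M$ be the convex core. The components of $M\setminus\mathcal C$ are called \emph{funnels}. Fix $o\in\mathcal C$ and put $\rho=\dist(o,\cdot)$. The following is a standard consequence of Ahlfors' finiteness theorem, tameness \cite{Ag,CG} and the work of Canary \cite{Ca1,Ca2}; see also \cite{BJ2,Bo}.

\begin{thm}\label{thm:structure}
We have $\lambda_2(\Lambda)=0$, and $\partial\mathcal C$ is compact. The core $\mathcal C$ has finitely many ends, called the \emph{degenerate ends}. They have disjoint neighbourhoods $E_1,\dots,E_k$, $k\ge1$, with $\mathcal C\setminus\bigcup E_i$ relatively compact, such that the sets $\{x\in E_i:|\rho(x)-r|\le1\}$ have uniformly bounded diameter.
\end{thm}

\subsection{The density of an end}

Let $\Delta\le0$ be the Laplacian and $G$ the Green function of $-\Delta$ on $M$. The Poisson kernel is
\[
 P(x,\xi)=\frac1\pi\Big(\frac{y}{y^2+|z-\xi|^2}\Big)^2,\qquad x=(z,y).
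\]
The next proposition is essentially known \cite{Su,BJ2}. We prove it in Sec.~\ref{sec:harmonic}, because we need this particular normalisation.

\begin{prop}\label{prop:h}
The limit $h_i(x)$ of $G(x,x')$, as $x'\to\infty$ in $E_i$, exists. The function $h_i$ is positive, harmonic and Lipschitz on $M$. It is bounded outside $E_i$ and maps $E_i$ quasi-isometrically to a half-line. Moreover $h_i=\int P(\cdot,\xi)\dd\nu_i(\xi)$, where $\nu_1,\dots,\nu_k$ are linearly independent finite measures on $\Lambda$.
\end{prop}

Fix a large common regular value $r_0$ of the $h_i$. After shrinking the $E_i$ we may assume that $E_i=\{h_i>r_0\}$. On $E_i$ put $\tau_i=h_i-r_0$, and let
\begin{gather*}
 m_i(r)=\vol\{x\in E_i:\tau_i(x)\le r\},\\
 w_i(\alpha)=\inf\Big\{\int_0^\infty\psi'^2\dd r+\alpha\int_0^\infty\psi^2\dd m_i\ :\ \psi(0)=1\Big\},\qquad\alpha>0.
\end{gather*}

\begin{defn}
The end $E_i$ has \emph{density} $\kappa_i$ if $m_i(r)/r\to\kappa_i$ as $r\to\infty$. It is \emph{regular} if $m_i(r)=\kappa_ir+O(r^{1-a})$ for some $a\in(0,1)$.
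\end{defn}

These notions do not depend on $r_0$. We shall see that $m_i(r)\asymp r$ for $r\ge1$, so a density is always positive and finite.

\subsection{Minkowski content and Hausdorff measure}

Let $\Lambda_\e=\{\xi\in\mathbb C:\dist(\xi,\Lambda)\le\e\}$. The \emph{local Minkowski content} of $\Lambda$ is the weak limit
\[
 \mathcal M(\Lambda,\cdot)=\lim_{\e\to0}\sqrt{\log(1/\e)}\;\lambda_2(\Lambda_\e\cap\cdot\,),
\]
if it exists. We call $\Lambda$ \emph{Minkowski measurable} if the total masses converge to a positive finite limit. With $\varphi$ as in \eqref{eq:gauge}, put
\[
 \mathcal H^\varphi(A)=\lim_{\delta\to0}\ \inf\Big\{\sum_j\varphi(\diam U_j):A\subset\bigcup_jU_j,\ \diam U_j\le\delta\Big\}.
\]

\section{Main results}\label{sec:main}

The first theorem needs no assumption beyond (A)--(C).

\begin{thm}\label{thm:main}
There are completely monotone functions $\theta_1,\dots,\theta_k$ with
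\[
 \alpha\int_0^\infty\ee^{-\alpha t}\theta_i(t)\dd t\sim w_i(\alpha)\quad(\alpha\to0)
\]
such that $\theta_i(t)\asymp t^{-1/2}$ and $q_i(t):=-\theta_i'(t)\asymp t^{-3/2}$ for $t\ge1$, and such that, with $R=\log(1/\e)$,
\[
 \sqrt R\,\Big(\lambda_2(\Lambda_\e\cap\cdot\,)-\sum_{i=1}^k\theta_i(R/2)\,\nu_i\Big)\longrightarrow0\quad\text{weakly as }\e\to0.
\]
In particular $\lambda_2(\Lambda_\e)\asymp(\log1/\e)^{-1/2}$.
\end{thm}

\begin{thm}\label{thm:criterion}
The local Minkowski content exists if and only if every degenerate end has a density. In that case
\[
 \mathcal M(\Lambda,\cdot)=\sqrt{\frac2\pi}\,\sum_{i=1}^k\sqrt{\kappa_i}\,\nu_i .
\]
If $k=1$, then $\Lambda$ is Minkowski measurable if and only if the end has a density.
\end{thm}

\begin{thm}\label{thm:hausdorff}
If every degenerate end is regular, then for all Borel sets $B\subset\mathbb C$
\[
 \mathcal M(\Lambda,B)=\frac{\sqrt\pi}{2}\,\mathcal H^\varphi(\Lambda\cap B).
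\]
\end{thm}

\section{Applications and examples}\label{sec:appl}

\subsection{Circle packings}

In this subsection every component of $\widehat{\mathbb C}\setminus\Lambda$ is assumed to be a round disc. Then $\Lambda$ is the residual set of a bounded circle packing. Let $\mathcal N_\e(B)$ be the number of circles of radius larger than $\e$ with centre in $B$.

\begin{thm}[Counting and equidistribution of circles]\label{thm:circles}
With $R=\log(1/\e)$,
\[
 R^{3/2}\Big(\e^2\mathcal N_\e-\frac1{4\pi}\sum_{i=1}^kq_i(R/2)\,\nu_i\Big)\longrightarrow0\quad\text{weakly as }\e\to0.
\]
In particular $\mathcal N_\e(\mathbb C)\asymp\e^{-2}R^{-3/2}$. The measures $\e^2R^{3/2}\mathcal N_\e$ converge if and only if every degenerate end has a density. Their limit is then $\mathcal M(\Lambda,\cdot)/(4\pi)$.
\end{thm}

Together with Thm.~\ref{thm:hausdorff} this gives the following.

\begin{cor}[The counting constant]\label{cor:constant}
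Suppose that every degenerate end is regular. For each Borel set $B$ with $\mathcal H^\varphi(\Lambda\cap\partial B)=0$,
\[
 \lim_{\e\to0}\e^2\Big(\log\frac1\e\Big)^{3/2}\mathcal N_\e(B)=\frac1{8\sqrt\pi}\,\mathcal H^\varphi(\Lambda\cap B).
\]
\end{cor}

\begin{rem}
The Euler characteristic of $\Lambda_\e$ is $-\mathcal N_\e(\mathbb C)+O(1)$. So, as for the Apollonian gaskets in \cite{KK}, the fractal Euler characteristic is a fixed multiple of the Minkowski content. Here the factor is $-1/(4\pi)$, and the two quantities require different powers of $\log(1/\e)$.
\end{rem}

\subsection{Orbit counting}

The same method replaces the two-sided bounds of \cite{Bo} by an asymptotic formula. No assumption on the shape of the components of $\widehat{\mathbb C}\setminus\Lambda$ is needed.

\begin{cor}\label{cor:orbit}
For $x,x'\in\HH$, as $R\to\infty$,
\[
 \#\{\gamma\in\Gamma:\dist(x,\gamma x')\le R\}\sim\frac\pi2\,\ee^{2R}\sum_{i=1}^kh_i(x)h_i(x')\,q_i(R/2).
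\]
If all ends have densities, the right hand side is asymptotic to
\[
 \sqrt{\pi/2}\;\ee^{2R}R^{-3/2}\sum_i\sqrt{\kappa_i}\,h_i(x)h_i(x').
\]
\end{cor}

\subsection{Periodic ends}\label{sec:periodic}

Let $N$ be a closed hyperbolic $3$-manifold fibred over the circle with connected fibre. Let $\omega$ be the harmonic $1$-form representing the primitive integral class of the fibration, and let $\widetilde N$ be the associated infinite cyclic cover. We call $E_i$ \emph{asymptotic to $N$} if a neighbourhood of this end is diffeomorphic to a neighbourhood of an end of $\widetilde N$, by a map with local bi-Lipschitz constant $1+O(\ee^{-c\rho})$ for some $c>0$.

\begin{prop}\label{prop:periodic}
An end asymptotic to $N$ is regular, with density $\vol(N)\,\|\omega\|_{L^2(N)}^2$.
\end{prop}

McMullen \cite[Ch.~3]{Mc} showed that iterating a pseudo-Anosov mapping class in a Bers slice of a closed surface produces a singly degenerate group whose degenerate end is asymptotic to the mapping torus. Thus the limit sets of these groups are Minkowski measurable, with content $\frac{\sqrt\pi}2\mathcal H^\varphi(\Lambda)$.

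Circle packings arise from a standard construction. Take a compact hyperbolisable acylindrical $3$-manifold with two boundary components $S_0,S_1$ of genus at least two, and double it along $S_0$. Give the double the hyperbolic structure in which both ends have the ending lamination of a fixed pseudo-Anosov map of $S_1$ \cite{Ohs}. By the ending lamination theorem \cite{BCM} the reflection is an isometry, so $S_0$ is totally geodesic. The fundamental group of one half then has the residual set of a circle packing as its limit set. Its degenerate end is one of McMullen's ends, so Cor.~\ref{cor:constant} applies.

\section{Preliminaries for the proofs}\label{sec:prelim}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(M)$, and $\En(v)=\|\nabla v\|^2$. The letters $c,C$ denote positive constants that may change from line to line. By (C), Harnack's inequality, interior gradient estimates, and the $L^1$ and $L^2$ Poincar\'e inequalities hold uniformly on balls of any fixed radius.

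\subsection{Harmonic functions on the ends}\label{sec:harmonic}

By (B), the Poincar\'e series converges at exponent $2$, so $G$ is finite. We use the following standard facts about such manifolds \cite{Gr}. The function $G(\cdot,x')$ is bounded and has finite energy outside any neighbourhood of $x'$. For $f\in C_c^\infty(M)$, the function $Gf$ is bounded and lies in the energy closure $\mathcal D_0$ of $C_c^\infty(M)$. For each compact set $K$,
\begin{equation}\label{eq:hardy}
 \|v\|_{L^2(K)}^2\lesssim_K\En(v)\qquad(v\in\mathcal D_0).
\end{equation}
Projecting to the compact set $\partial\mathcal C$ gives $G(x,o)\lesssim\ee^{-2\dist(x,\mathcal C)}$ far out in the funnels. The volume of the funnels grows like $\ee^{2\dist(\cdot,\mathcal C)}$. Hence $G(\cdot,o)$ is square integrable there.

Fix a degenerate end $E$. For large $r$ let $\chi_r$ equal $\min\{1,(\rho-r)_+\}$ on $E$ and $0$ elsewhere. The \emph{flux} of a function $v$ is $\Phi_r(v)=\int\nabla v\cdot\nabla\chi_r$. If $v$ is harmonic on $E$, the flux does not depend on $r$. If $v$ also has finite energy on $E$, the flux is zero by the Cauchy--Schwarz inequality.

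\begin{lem}\label{lem:decay}
Let $v$ be Lipschitz on $E$, with $\Phi_r(v)\to0$ as $r\to\infty$. Suppose that $|\int\nabla v\cdot\nabla\phi|\lesssim\int\ee^{-c\rho}|\nabla\phi|$ for all Lipschitz $\phi$ with compact support in $E$. Then $v$ is bounded. If $v$ is harmonic, it converges to a constant, and both $v$ and $\nabla v$ converge exponentially fast in $\rho$.
\end{lem}

\begin{proof}
Taking $\phi=\chi_r-\chi_{r'}$ and letting $r'\to\infty$ gives $|\Phi_r(v)|\lesssim\ee^{-cr}$. Let $e(r)$ be the energy of $v$ on $\{x\in E:|\rho-r|\le\ell\}$, with $\ell$ large and fixed. By Thm.~\ref{thm:structure}, the support of $\nabla\chi_r$ lies in a ball of bounded radius. Subtract from $v$ its mean on this ball, which is $O(r)$, and apply the Poincar\'e inequality. This gives $|\int v\nabla v\cdot\nabla\chi_r|\lesssim e(r)+\ee^{-cr/2}$. Now $\phi=(\chi_r-\chi_{r'})v$ gives
\[
 \int(\chi_r-\chi_{r'})|\nabla v|^2\lesssim e(r)+e(r')+\ee^{-cr/2}.
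\]
Since $e$ is bounded, the total energy is finite, and so $e(r')\to0$. The energy $T(r)$ on $E\cap\{\rho>r\}$ therefore satisfies
\[
 T(r+\ell)\lesssim T(r-\ell)-T(r+\ell)+\ee^{-cr/2}.
\]
Hence $T$ decays exponentially. The assertions follow from the Poincar\'e inequality and interior estimates.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:h}]
Lem.~\ref{lem:decay} applies to $G(x,\cdot)$, so the limit $h_i$ exists. By Harnack's inequality the convergence is locally uniform, and $h_i$ is harmonic. In the same way, for $f\in C_c^\infty(M)$,
\begin{equation}\label{eq:Gf}
 Gf=\langle f,h_i\rangle+O(\ee^{-c\rho})\quad\text{on }E_i .
\end{equation}
Let $x'$ lie far out in $E_i$. The flux of $G(\cdot,x')$ vanishes beyond $x'$ and in the other ends. Since $-\Delta G(\cdot,x')=\delta_{x'}$, the flux in $E_i$ before $x'$ equals $1$. Thus
\begin{equation}\label{eq:flux}
 h_i\text{ has flux $1$ in }E_i\text{ and flux $0$ in }E_j\text{ for }j\ne i.
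\end{equation}
In particular the $h_i$ are positive and linearly independent. The maximum principle, applied to the Green functions of an exhaustion, gives $h_i\lesssim G(\cdot,o)$ outside $E_i$. So $h_i$ is bounded there, converges exponentially in the other degenerate ends, and tends to zero at $\widehat{\mathbb C}\setminus\Lambda$. Its Herglotz measure $\nu_i$ is therefore carried by $\Lambda$.

Next, $h_i\to\infty$ in $E_i$. Otherwise Harnack's inequality and the maximum principle would make $h_i$ bounded. Integration by parts would then give it finite energy on $E_i$, contrary to \eqref{eq:flux}. We may therefore compute the flux with a cut-off that is a function of $h_i$, and obtain
\begin{equation}\label{eq:energy}
 \int_{\{r<h_i<r'\}}|\nabla h_i|^2=r'-r\qquad\text{for large }r<r'.
\end{equation}

Let $\mathrm{osc}(r)$ be the oscillation of $h_i$ on $E_i\cap\{|\rho-r|\le1\}$. By \eqref{eq:energy}, the energy of $h_i$ on a ball far out in $E_i$ is at most its oscillation on that ball. Interior estimates thus give $\mathrm{osc}(r)^2\le C\max_{|r'-r|\le C}\mathrm{osc}(r')$ for large $r$. By Harnack's inequality $\mathrm{osc}(r)$ grows at most exponentially. Iterating $n$ times and letting $n\to\infty$ shows that it is bounded. Hence $h_i$ is Lipschitz.

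Finally, by \eqref{eq:flux} the energy of $h_i$ between the levels $\rho=r$ and $\rho=r'>r$ is at least $c(r'-r-1)$. By \eqref{eq:energy} and the maximum principle it is at most $|h_i(x)-h_i(x')|+C$, where $x$ and $x'$ lie on the two levels. So $h_i$ is a quasi-isometry on $E_i$.
\end{proof}

It follows that the \emph{blocks} $Q_{ij}=\{x\in E_i:j\le\tau_i<j+1\}$, $j\ge0$, have bounded diameter. By \eqref{eq:energy} their volumes are bounded below. In particular $m_i(r)\asymp r$ for $r\ge1$.

\subsection{Strings}

For $0<\alpha\le1$ we have
\begin{equation}\label{eq:w}
 w_i(\alpha)\asymp\sqrt\alpha .
\end{equation}
For the upper bound take $\psi(r)=(1-\sqrt\alpha\,r)_+$. For the lower bound use
\[
 1\le2\|\psi\|_{L^2(\mathrm dr)}\|\psi'\|_{L^2(\mathrm dr)}\quad\text{and}\quad\int\psi^2\dd r\lesssim\int\psi^2\dd m_i+\int\psi'^2\dd r .
\]
The function $1/w_i$ is the characteristic function of the Krein string with mass function $m_i$. We need the following case of Kasahara's Tauberian theorem.

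\begin{thm}[\cite{Ka}]\label{thm:kasahara}
Let $0<\kappa<\infty$. Then $m_i(r)\sim\kappa r$ as $r\to\infty$ if and only if $w_i(\alpha)\sim\sqrt{\kappa\alpha}$ as $\alpha\to0$.
\end{thm}

\subsection{The law of the iterated logarithm and densities}

Put $L(u)=\sqrt{2u\log\log u}$. Let $X$ be a three-dimensional Bessel process with bounded starting point. Then $\limsup_{u\to\infty}X(u)/L(u)=1$ almost surely. Moreover, for $0<\eta<1$ and large $T$,
\begin{equation}\label{eq:lilrate}
 \mathbb P\big(X(u)\le(1-\eta)L(u)\text{ for all }u\in[\sqrt T,T/2]\big)\lesssim1/\log T .
\end{equation}
To see this, write $X$ as the modulus of a Brownian motion with first coordinate $W$. Take $u_n=p^n$ with $p=p(\eta)$ large. The interval $[\sqrt T,T/2]$ contains at least $c\log T$ of the $u_n$. Each of the corresponding independent events
\[
 |W(u_n)-W(u_{n-1})|>(1-\eta)\big(L(u_n)+L(u_{n-1})\big)
\]
has probability at least $(\log T)^{-1+\eta/2}$, and each excludes the event in \eqref{eq:lilrate}.

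For a finite Borel measure $\nu$ on $\mathbb C$, let $D_\nu(\xi)$ be the upper limit of $\nu(U)/\varphi(\diam U)$ over closed sets $U\ni\xi$ with $\diam U\to0$.

\begin{thm}[{\cite[2.10.17--18]{Fe}}]\label{thm:density}
Let $A$ be a Borel set and $c_0>0$. If $D_\nu\le c_0$ on $A$, then $\nu(A)\le c_0\mathcal H^\varphi(A)$. If $D_\nu\ge c_0$ on $A$, then $c_0\mathcal H^\varphi(A)\le\nu(A)$.
\end{thm}

\section{Proofs}\label{sec:proofs}

\subsection{The bottom of the spectrum}

All functions are real-valued.

\begin{lem}\label{lem:resolvent}
For $f\in C_c^\infty(M)$, as $\alpha\to0$,
\[
 \langle Gf,f\rangle-\langle(\alpha-\Delta)^{-1}f,f\rangle=\sum_{i=1}^k\langle f,h_i\rangle^2\,w_i(\alpha)+O(\alpha^{3/4}).
\]
\end{lem}

\begin{proof}
Put $U=Gf$ and $a_i=\langle f,h_i\rangle$. We have
\[
 \langle(\alpha-\Delta)^{-1}f,f\rangle=\sup_v\big(2\langle f,v\rangle-\En(v)-\alpha\|v\|^2\big).
\]
Also $\langle f,v\rangle=\int\nabla U\cdot\nabla v$ and $\langle Gf,f\rangle=\En(U)$. So the left hand side in the lemma equals
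\begin{equation}\label{eq:inf}
 \inf_v\big(\En(U-v)+\alpha\|v\|^2\big).
\end{equation}
The infimum may be taken over $H^1(M)$ or over $C_c^\infty(M)$.

\emph{Upper bound.} Let $\psi_i$ be admissible for $w_i(\alpha)$. By truncation we may assume $0\le\psi_i\le1$. Put $v=U-a_i(1-\psi_i(\tau_i))$ on $E_i$, and $v=U$ elsewhere. By \eqref{eq:energy}, $\En(U-v)=\sum a_i^2\int\psi_i'^2\dd r$. By \eqref{eq:Gf}, and since $U$ is square integrable on the funnels, $\|v\|^2=\sum a_i^2\int\psi_i^2\dd m_i+O(1)$. Hence \eqref{eq:inf} is at most $\sum a_i^2w_i(\alpha)+O(\alpha)$.

\emph{Lower bound.} By the upper bound and \eqref{eq:w}, we need only consider $v\in C_c^\infty(M)$ for which $z=U-v$ satisfies $\En(z)+\alpha\|v\|^2\lesssim\sqrt\alpha$. For regular values $r$ of $\tau_i$ put
\[
 \zeta_i(r)=\int_{\{\tau_i=r\}}z\,|\nabla\tau_i|\dd A .
\]
As $\tau_i$ is harmonic, $\zeta_i(r')-\zeta_i(r)=\int_{\{r<\tau_i<r'\}}\nabla z\cdot\nabla\tau_i$. So $\zeta_i$ extends to an absolutely continuous function. By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
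\begin{equation}\label{eq:zeta}
 \int_0^\infty\zeta_i'^2\dd r\le\int_{E_i}|\nabla z|^2 .
\end{equation}
By the coarea formula, $\int_j^{j+1}\zeta_i\dd r$ is the mean of $z$ for the measure $|\nabla\tau_i|^2\dd\vol$ on $Q_{ij}$. This is a probability measure of bounded density. The Poincar\'e inequality on balls containing the blocks, together with \eqref{eq:zeta} and \eqref{eq:hardy}, yields
\[
 \|z-\zeta_i(\tau_i)\|_{L^2(E_i)}+|\zeta_i(0)|\lesssim\En(z)^{1/2}\lesssim\alpha^{1/4}.
\]
Thus $\psi_i=a_i-\zeta_i$ satisfies $\psi_i(0)=a_i+O(\alpha^{1/4})$. By \eqref{eq:Gf}, also $\|v-\psi_i(\tau_i)\|_{L^2(E_i)}=O(1)$. As $\|v\|\lesssim\alpha^{-1/4}$, we conclude that
\begin{align*}
 \En(z)+\alpha\|v\|^2&\ge\sum_i\Big(\int\psi_i'^2\dd r+\alpha\int\psi_i^2\dd m_i\Big)-O(\alpha^{3/4})\\
 &\ge\sum_i\psi_i(0)^2w_i(\alpha)-O(\alpha^{3/4})=\sum_ia_i^2w_i(\alpha)-O(\alpha^{3/4}).\qedhere
\end{align*}
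\end{proof}

For $f,g\in C_c^\infty(M)$ let $\mu_{f,g}$ be the spectral measure of $-\Delta$, and put $\sigma_{f,g}(\mathrm ds)=s^{-1}\mu_{f,g}(\mathrm ds)$. This is a finite signed measure on $(0,\infty)$, because $\langle Gf,f\rangle$ and $\langle Gg,g\rangle$ are finite. By polarisation, Lem.~\ref{lem:resolvent} says that
\begin{equation}\label{eq:stieltjes}
 \int\frac{\sigma_{f,g}(\mathrm ds)}{s+\alpha}=\sum_i\langle f,h_i\rangle\langle g,h_i\rangle\frac{w_i(\alpha)}\alpha+O(\alpha^{-1/4}).
\end{equation}
Choose $f_i\in C_c^\infty(M)$ with $\langle f_i,h_j\rangle=\delta_{ij}$. Put $\sigma_i=\sigma_{f_i,f_i}\ge0$ and define
\[
 \theta_i(t)=\int\ee^{-st}\sigma_i(\mathrm ds),\qquad\text{so that}\qquad q_i(t)=\int s\,\ee^{-st}\sigma_i(\mathrm ds).
\]
Let $K_Rf(x)$ be the integral of $f$ over the ball $B(x,R)\subset\HH$.

\begin{lem}\label{lem:ball}
The functions $\theta_i,q_i$ have the properties listed in Thm.~\ref{thm:main}, and $q_i'(t)=O(t^{-5/2})$. For $f,g\in C_c^\infty(M)$, as $R\to\infty$,
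\[
 \langle K_Rg,f\rangle=\frac\pi2\,\ee^{2R}\Big(\sum_i\langle f,h_i\rangle\langle g,h_i\rangle\,q_i(R/2)+o(R^{-3/2})\Big).
\]
\end{lem}

\begin{proof}
The Laplace transform of $\theta_i$ is given by \eqref{eq:stieltjes}. For a measure $\sigma$ write $\sigma^{t}(A)=\sqrt t\,\sigma(A/t)$. By \eqref{eq:stieltjes} and \eqref{eq:w}, $\sigma_{f,f}[0,s]\lesssim\sqrt s$ for all $s>0$. The same bound holds for $|\sigma_{f,g}|$ and, uniformly in $t$, for $|\sigma_{f,g}^t|$. So these families are vaguely precompact, and their Stieltjes transforms pass to vague limits. The bound also gives the upper estimates for $\theta_i$, $q_i$ and $|q_i'|$.

As $t\to\infty$, every vague limit of $\sigma_i^t$ has Stieltjes transform $\asymp\alpha^{-1/2}$. It is therefore a non-zero measure, and it has no atom at $0$. This proves the lower estimates for $\theta_i$ and $q_i$. By \eqref{eq:stieltjes}, every vague limit of
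\begin{equation}\label{eq:vague}
 \sigma_{f,g}^t-\sum_i\langle f,h_i\rangle\langle g,h_i\rangle\,\sigma_i^t
\end{equation}
has vanishing Stieltjes transform. So \eqref{eq:vague} tends to zero vaguely.

The radial operator $K_R$ is a function of $-\Delta$. Its multiplier is
\[
 \frac\pi2\,\ee^{2R}\beta_R(s):=4\pi\int_0^R\frac{\sinh(r\sqrt{1-s})}{\sqrt{1-s}}\,\sinh r\dd r .
\]
From this formula, $|\beta_R(s)|\lesssim\ee^{-sR/2}$ for $s\le1/2$, and $|\beta_R(s)|\lesssim\ee^{-cR}$ for $s\ge1/2$. With $t=R/2$, also $\beta_R(s/t)\to\ee^{-s}$ locally uniformly in $s\ge0$. Therefore
\[
 \int\beta_R\dd\mu_{f,g}=t^{-3/2}\Big(\int s\,\ee^{-s}\sigma_{f,g}^t(\mathrm ds)+o(1)\Big).
\]
The claim now follows from the convergence of \eqref{eq:vague}.
\end{proof}

The bounds on the derivatives show that a bounded shift of $t$ does not change the asymptotics of $\theta_i$ or $q_i$. Thm.~\ref{thm:kasahara}, Karamata's Tauberian theorem and the monotone density theorem give
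\begin{equation}\label{eq:equiv}
 m_i(r)\sim\kappa r\iff\theta_i(t)\sim\sqrt{\frac{\kappa}{\pi t}}\iff q_i(t)\sim\frac12\sqrt{\frac\kappa\pi}\;t^{-3/2}.
\end{equation}

Let $0<\eta\le1/4$, and let $b$ be a smooth radial probability density on $\HH$ supported in a ball of radius $\eta$. Write $b_x\in C_c^\infty(M)$ for the periodisation of its translate centred at $x$. Then $\langle b_x,v\rangle=(b*v)(x)$. By the mean value property, $\langle b_x,h_i\rangle=h_i(x)$.

\begin{proof}[Proof of Cor.~\ref{cor:orbit}]
The number $\langle K_Rb_x,b_{x'}\rangle$ lies between the orbit counts at radii $R-2\eta$ and $R+2\eta$. Apply Lem.~\ref{lem:ball} and let $\eta\to0$. The second statement follows from \eqref{eq:equiv}.
\end{proof}

\subsection{The Minkowski content}

Let $S_Ru(x)$ be the mean of $u$ over the sphere of radius $R$ about $x\in\HH$.

\begin{lem}\label{lem:means}
Let $u_0$ be the indicator function of $\mathcal C$ or of its $1$-neighbourhood, and put $u=b*b*u_0$. For each $x\in\HH$, as $R\to\infty$,
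\begin{align*}
 \partial_RS_Ru(x)&=-\tfrac12\sum_ih_i(x)\,q_i(R/2)+o(R^{-3/2}),\\
 S_Ru(x)&=\sum_ih_i(x)\,\theta_i(R/2)+o(R^{-1/2}).
\end{align*}
\end{lem}

\begin{proof}
The function $b*u_0$ equals $1$ far out in the degenerate ends and $0$ far out in the funnels. So $g=\Delta(b*u_0)$ lies in $C_c^\infty(M)$. By \eqref{eq:flux},
\[
 \langle g,h_i\rangle=-\int\nabla(b*u_0)\cdot\nabla h_i=-1 .
\]
Radial convolutions commute with each other and with $\Delta$. The divergence theorem thus gives
\[
 4\pi\sinh^2R\;\partial_RS_Ru(x)=K_R(\Delta u)(x)=\langle K_Rg,b_x\rangle .
\]
Lem.~\ref{lem:ball} now yields the first formula. Since $\lambda_2(\Lambda)=0$, almost every ray from $x$ leaves the support of $u$ for good. Hence $S_Ru(x)\to0$, and integration over $[R,\infty)$ gives the second formula.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main} and Thm.~\ref{thm:criterion}]
Let $u_0$ be the indicator function of the $1$-neighbourhood of $\mathcal C$. Fix $x$, and let $x_R(\xi)$ be the point at distance $R$ from $x$ on the ray towards $\xi$. Let $R$ be large. If $\dist(\xi,\Lambda)\le c\,\ee^{-R}$, then $x_R(\xi)$ lies within $1/2$ of the convex hull of $\Lambda$, so $u(x_R(\xi))=1$. The hull avoids the open half-ball over any disc disjoint from $\Lambda$. Hence $u(x_R(\xi))>0$ implies $\dist(\xi,\Lambda)\le C\ee^{-R}$. Here $c$ and $C$ depend on $x$. It follows that
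\[
 \int_{\Lambda_{c\ee^{-R}}}P(x,\cdot)\dd\lambda_2\le S_Ru(x)\le\int_{\Lambda_{C\ee^{-R}}}P(x,\cdot)\dd\lambda_2 .
\]
By Lem.~\ref{lem:means}, the Poisson integrals of the signed measures in Thm.~\ref{thm:main} tend to zero at every $x$. These measures have bounded total variation and are supported in a fixed compact set. A measure is determined by its Poisson integral, so they tend to zero weakly.

Since the $\nu_i$ are linearly independent, the local Minkowski content exists if and only if each $\sqrt t\,\theta_i(t)$ converges. Thm.~\ref{thm:criterion} now follows from \eqref{eq:equiv}.
\end{proof}

\subsection{Counting circles}

\begin{proof}[Proof of Thm.~\ref{thm:circles}]
The convex hull of $\Lambda$ is the complement of the disjoint open half-spaces over the discs. Let $d_j(x)$ be the signed distance from $x$ to the plane over the $j$-th circle, negative inside the corresponding half-space. Put $n(x,R)=\#\{j:|d_j(x)|<R\}$.

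If $|d_j|<R$, the $j$-th half-space contains the fraction $\frac12(1-\tanh d_j/\tanh R)$ of the sphere of radius $R$ about $x$. Also $\sum_j\frac12(1-\tanh d_j)\le1$, since this is the total visual measure of the discs. For $u_0=\mathbf 1_{\mathcal C}$ we therefore get
\[
 -2\sinh^2R\;\partial_RS_Ru_0(x)=\sum_{|d_j(x)|<R}\tanh d_j(x)=n(x,R)+O(1),
\]
uniformly in $x$. Convolve with $b*b$. The convolution of $n(\cdot,R)$, evaluated at $x$, lies between $n(x,R-2\eta)$ and $n(x,R+2\eta)$. Applying Lem.~\ref{lem:means} and letting $\eta\to0$ gives
\begin{equation}\label{eq:n}
 n(x,R)\sim\tfrac14\,\ee^{2R}\sum_ih_i(x)\,q_i(R/2).
\end{equation}

It remains to pass to Euclidean radii and to localise. Let $\xi_j$ and $r_j$ be the centres and radii of the circles. For fixed $x=(z,y)$, as $r_j\to0$,
\[
 d_j(x)=\log(1/r_j)+\beta_x(\xi_j)+o(1),\qquad\beta_x(\xi)=\log\frac{y^2+|z-\xi|^2}{y}.
\]
Note that $\ee^{-2\beta_x}=\pi P(x,\cdot)$. On $\mathbb C\times\mathbb R$ consider the measures
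\[
 \Theta_R=R^{3/2}\sum_j\pi r_j^2\,\delta_{(\xi_j,\ \log(1/r_j)-R)} .
\]
By \eqref{eq:n}, $\limsup_R\Theta_R(\mathbb C\times[a,a+1])$ is bounded independently of $a$. Take a sequence $R\to\infty$ along which $\Theta_R\to\Theta$ vaguely and $R^{3/2}q_i(R/2)\to c_i$ for all $i$. For $\psi\in C_c^1(\mathbb R)$, \eqref{eq:n} gives
\[
 \int P(x,\xi)\,\psi(a+\beta_x(\xi))\dd\Theta(\xi,a)=\lim R^{3/2}\sum_j\ee^{-2d_j}\psi(d_j-R)=\tfrac12\sum_ic_ih_i(x)\int\psi .
\]
So the translation-bounded signed measure $\Theta-\frac12\sum c_i\nu_i\otimes\mathrm da$ annihilates all translates of the integrable functions
\[
 (\xi,a)\mapsto P((0,y),\xi)\,\psi\big(a+\beta_{(0,y)}(\xi)\big),\qquad y>0,\ \psi\in C_c^1(\mathbb R).
\]
Substitute $\xi=y\xi'$. The Fourier transform of such a function at $(\zeta,t)\in\mathbb R^2\times\mathbb R$ then has modulus
\[
 |\widehat\psi(t)|\,\Big|\frac1\pi\int(1+|\xi'|^2)^{-2+\mathrm it}\,\ee^{-\mathrm iy\zeta\cdot\xi'}\dd\lambda_2(\xi')\Big| .
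\]
This tends to $|\widehat\psi(t)|/|1-\mathrm it|$ as $y\to0$. So these transforms have no common zero. Wiener's Tauberian theorem, applied to mollifications of the signed measure, gives $\Theta=\frac12\sum c_i\nu_i\otimes\mathrm da$.

For continuous $\phi$ and $\e=\ee^{-R}$ we have
\[
 \e^2R^{3/2}\int\phi\dd\mathcal N_\e=\frac1\pi\int_{\{a<0\}}\phi(\xi)\,\ee^{2a}\dd\Theta_R .
\]
By \eqref{eq:n}, the part with $a<-K$ contributes $O(\ee^{-2K})$ in the limit. So along our sequence the expression tends to $\frac1{4\pi}\sum c_i\int\phi\dd\nu_i$. Every sequence $R\to\infty$ has a subsequence of this kind, which proves the first assertion. The others follow from \eqref{eq:equiv} and Thm.~\ref{thm:criterion}.
\end{proof}

\subsection{The Hausdorff measure}

Assume now that all ends are regular, with a common exponent $a$. Put
\[
 H=\sum_i\sqrt{\kappa_i}\,h_i,\qquad\nu=\sum_i\sqrt{\kappa_i}\,\nu_i,\qquad H_s(\xi)=H(\xi,\ee^{-s}).
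\]
On $E_i$ we have $\nabla H=\sqrt{\kappa_i}\,\nabla h_i+O(\ee^{-c\rho})$. So \eqref{eq:energy} gives, for $r\ge1$,
\begin{equation}\label{eq:partial}
 \int_{E_i\cap\{\tau_i<r\}}\big(1-|\nabla H|^2\big)=m_i(r)-\kappa_ir+O(1)=O(r^{1-a}).
\end{equation}
In other words, $|\nabla H|^2$ has mean $1$ in every end.

Let $(B_t)$ be the $H$-transform of Brownian motion on $\HH$, with generator $\Delta+2H^{-1}\nabla H\cdot\nabla$. We start it from a smooth compactly supported density, and use the same notation for its projection to $M$. By It\^o's formula,
\begin{equation}\label{eq:bessel}
 H(B_t)=X(A_t),\qquad A_t=2\int_0^t|\nabla H|^2(B_u)\dd u,
\end{equation}
where $X$ is a three-dimensional Bessel process.

\begin{lem}\label{lem:clock}
For each $\eta>0$,
\[
 \mathbb P\big(|A_t-2t|>\eta t\text{ for some }t\ge T\big)\lesssim T^{-1/2}.
\]
\end{lem}

\begin{proof}
Fix a large $t$. Put $\delta=a/8$, $J=\lceil t^{1/2+\delta}\rceil$ and $K=J^{1-a}$. Let $F=1-|\nabla H|^2$ on the blocks $Q_{ij}$ with $j<J$, and $F=0$ elsewhere. We claim that
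\begin{equation}\label{eq:form}
 \Big|\int Fv^2\Big|\lesssim K\,\|v\|\,\|\nabla v\|\qquad(v\in C_c^\infty(M)).
\end{equation}
Let $c_{ij}$ be the mean of $v^2$ on $Q_{ij}$. It vanishes for large $j$. The $L^1$ Poincar\'e inequality gives
\[
 \sum_j\Big(\int_{Q_{ij}}|v^2-c_{ij}|+|c_{i,j+1}-c_{ij}|\Big)\lesssim\int|\nabla(v^2)|\le2\|v\|\,\|\nabla v\| .
\]
By \eqref{eq:partial}, all partial sums of $\sum_j\int_{Q_{ij}}F$ are $O(K)$. Summation by parts proves \eqref{eq:form}.

By \eqref{eq:form}, the spectrum of $\Delta+\vartheta F$ lies below $C\vartheta^2K^2$ for every real $\vartheta$. Let $\mathcal G$ be the event that $H(B_u)\le cJ$ for all $u\le t$. Here $c$ is so small that on $\mathcal G$ the path avoids the blocks with $j\ge J$. Since $A_t\lesssim t$, \eqref{eq:bessel} gives $\mathbb P(\mathcal G^c)\lesssim\exp(-ct^{2\delta})$.

The function $H$ is square integrable on the funnels, so $\|H\mathbf 1_{\{H\le cJ\}}\|\lesssim J^{3/2}$. The Feynman--Kac formula for the $H$-transform therefore yields
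\[
 \mathbb E\Big[\exp\Big(\vartheta\int_0^tF(B_u)\dd u\Big);\ \mathcal G\Big]\lesssim\big\|\ee^{t(\Delta+\vartheta F)}\big(H\mathbf 1_{\{H\le cJ\}}\big)\big\|\lesssim J^{3/2}\,\ee^{C\vartheta^2K^2t}.
\]
Optimising over $\vartheta$, with both signs, gives
\[
 \mathbb P\Big(\mathcal G\text{ and }\Big|\int_0^tF(B_u)\dd u\Big|>t^{1-\delta}\Big)\lesssim J^{3/2}\exp\big(-ct^{1-2\delta}/K^2\big)\lesssim J^{3/2}\exp(-ct^{a/2}).
\]

The total time spent outside $\bigcup E_i$ has finite expectation, because $G(o,\cdot)H$ is integrable there. It exceeds $\sqrt t$ with probability $O(t^{-1/2})$. On $\mathcal G$, the difference between $2t-A_t$ and $2\int_0^tF(B_u)\dd u$ is at most a constant times this time. Altogether
\[
 \mathbb P\big(|A_t-2t|>Ct^{1-\delta}\big)\lesssim t^{-1/2}.
\]
Sum this over a geometric sequence of times with ratio close to $1$, and use that $A_t$ is increasing.
\end{proof}

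\begin{lem}\label{lem:rays}
For $\nu$-almost every $\xi$ we have $\limsup_{s\to\infty}H_s(\xi)/L(s)=1$. Moreover, for $0<\eta<1$ and large $T$,
\begin{equation}\label{eq:slow}
 \nu\big\{\xi:H_s(\xi)\le(1-\eta)L(s)\text{ for all }s\in[T^{1/3},T]\big\}\lesssim1/\log T .
\end{equation}
\end{lem}

\begin{proof}
The process converges to a boundary point $\xi$. Given the starting point $x$, this point has law $P(x,\xi)\,\nu(\mathrm d\xi)/H(x)$, which is comparable to $\nu$. Given $\xi$, the process is Brownian motion conditioned to converge to $\xi$.

Apply the inversion in the unit sphere about $\xi$, and move $\xi$ to the origin. The point $(\xi,\ee^{-s})$ becomes $(0,\ee^s)$. The conditioned process becomes $(Z_t,\ee^{s_t})$, where
\[
 s_t=s_0+2t+\sqrt2\,W_t,\qquad\mathrm dZ_t=\sqrt2\,\ee^{s_t}\dd W_t',
\]
and $W$, $W'$ are independent real and planar Brownian motions. The variable $\max_{u\le t}s_u-s_t$ has an exponential tail, uniformly in $t$. The clock of $Z$ is at most $2t\exp(2\max_{u\le t}s_u)$. Gaussian tail bounds and a union bound over unit time intervals therefore show the following. Outside an event of probability $O(1/T)$, uniformly in $\xi$,
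\[
 |s_t-2t|\le t^{2/3}\quad\text{and}\quad\dist\big(B_t,(\xi,\ee^{-s_t})\big)\le t^{1/4}\qquad\text{for all }t\ge T .
\]
Since $H$ is Lipschitz, \eqref{eq:bessel} then gives $H_{s_t}(\xi)=X(A_t)+O(t^{1/4})$. Both $s_t$ and $A_t$ are continuous, and $A_t/s_t\to1$ almost surely by Lem.~\ref{lem:clock}. So the first assertion follows from the law of the iterated logarithm for $X$.

For the second, apply the last display and Lem.~\ref{lem:clock} at times $t\ge\sqrt T/4$. Outside an event of probability $O(T^{-1/4})$, the condition in \eqref{eq:slow} forces $X(u)\le(1-\eta/2)L(u)$ on $[\sqrt T,T/2]$. Now use \eqref{eq:lilrate}.
\end{proof}

At places where $H$ is large, $\nu$ is close to a multiple of Lebesgue measure. This is why the exact Hausdorff measure can be computed.

\begin{lem}\label{lem:flat}
For each $\eta>0$ there is $C$ such that every convex set $U$ contained in the closed disc of radius $r$ about $\xi$ satisfies
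\[
 |\nu(U)-H(\xi,r)\,\lambda_2(U)|\le\big(\eta H(\xi,r)+C\big)r^2 .
\]
\end{lem}

\begin{proof}
The Poisson formula gives $\nu(U)\lesssim H(\xi,r)r^2$. So it suffices to consider sequences with $H(\xi_n,r_n)\to\infty$. Rescale the discs to the unit disc, and divide $H$ by $H(\xi_n,r_n)$. Since $H$ is Lipschitz, the resulting positive harmonic functions tend to $1$ locally uniformly. By uniqueness of the Herglotz representation, their boundary measures tend vaguely to $\lambda_2$. Such convergence is uniform over the convex subsets of the unit disc.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:hausdorff}]
A set of diameter $r$ has a convex hull of area at most $\pi r^2/4$, with equality for discs. Also $\varphi(\ee^{-s})=\ee^{-2s}L(s)/\sqrt2$. So Lem.~\ref{lem:flat} gives
\[
 D_\nu(\xi)=c_0\limsup_{s\to\infty}\frac{H_s(\xi)}{L(s)},\qquad c_0=\frac{\pi\sqrt2}4 .
\]
Let $A=\{\xi\in\Lambda:D_\nu(\xi)\ge c_0\}$. By Lem.~\ref{lem:rays}, $D_\nu=c_0$ holds $\nu$-almost everywhere. Thm.~\ref{thm:density} then shows that $\nu=c_0\mathcal H^\varphi(A\cap\cdot\,)$.

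We claim that $\mathcal H^\varphi(\Lambda\setminus A)=0$. The set $\Lambda\setminus A$ is a countable union of sets
\[
 Z=\{\xi\in\Lambda:H_s(\xi)\le(1-2\eta)L(s)\text{ for all }s\ge s_0\},\qquad0<\eta<\tfrac12 .
\]
Fix such a set. Let $T$ be large and put $p=\sqrt T/\log\log T$. For a large constant $C$, let $Y\subset M$ be the set of points within distance $C$ of $\mathcal C$ at which $H\le p+C$. By Prop.~\ref{prop:h}, $\vol(Y)\lesssim p$.

In the coordinates $(\xi,\ee^{-s})$ we have $\mathrm d\lambda_2\dd s=y^2\dd\vol$. On $\Lambda_1\times(0,1)$, the function $y^2$ is at most a constant times the Green function of $\HH$ with pole at a lift of $o$. Unfolding gives
\[
 \int_T^{2T}\lambda_2\{\xi\in\Lambda_1:(\xi,\ee^{-s})\text{ projects to }Y\}\dd s\lesssim\int_YG(o,\cdot)\dd\vol\lesssim p .
\]
Choose $R\in[T,2T]$ at which the integrand is $O(p/T)$. Cover $Z$ by discs of radius $\ee^{-R}$, with centres in $Z$ and bounded overlap. There are two kinds of discs.
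\begin{enumerate}[label=(\roman*)]
\item Suppose that $H_R\le p$ at the centre. Then $(\xi,\ee^{-R})$ projects to $Y$ for every $\xi$ in the disc. So these discs have total area $O(p/T)$.
\item Suppose that $H_R>p$ at the centre. By Lem.~\ref{lem:flat}, the area of the disc is $O(1/p)$ times its $\nu$-measure. Since $H$ is Lipschitz, the disc lies in the set in \eqref{eq:slow}. So these discs have total area $O(1/(p\log T))$.
\end{enumerate}
The sum of $\varphi(\diam)$ over the cover is therefore at most a constant times
\[
 \sqrt{T\log\log T}\,\Big(\frac pT+\frac1{p\log T}\Big)=\frac1{\sqrt{\log\log T}}+\frac{(\log\log T)^{3/2}}{\log T}.
\]
This tends to zero as $T\to\infty$, which proves the claim.

Thus $\nu=c_0\mathcal H^\varphi(\Lambda\cap\cdot\,)$. By Thm.~\ref{thm:criterion}, $\mathcal M(\Lambda,\cdot)=\sqrt{2/\pi}\,\nu$. Finally $\sqrt{2/\pi}\,c_0=\sqrt\pi/2$.
\end{proof}

\subsection{Periodic ends}

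\begin{proof}[Proof of Prop.~\ref{prop:periodic}]
On $\widetilde N$ let $h^*$ be a primitive of $\pm\omega/\|\omega\|^2$, with the sign chosen so that $h^*\to+\infty$ in the relevant end. This function is harmonic. The integral of $*\omega$ over a fibre is $\|\omega\|^2$, so $h^*$ has flux $1$. A generator of the deck group changes $h^*$ by $\|\omega\|^{-2}$. Hence in $\widetilde N$
\[
 \vol\{r_0<h^*\le r_0+r\}=\vol(N)\,\|\omega\|^2\,r+O(1).
\]
Transplant $h^*$ to $E_i$. The distortion is $1+O(\ee^{-c\rho})$, so this volume formula persists, and $v=h_i-h^*$ satisfies the hypotheses of Lem.~\ref{lem:decay}. Thus $h_i=h^*+O(1)$, and $m_i(r)=\vol(N)\|\omega\|^2r+O(1)$.
\end{proof}

\end{document}
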